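\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}
\newcommand{\mbf}[1]{\mathbf{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\diff}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{Gaussian Entries and Gumbel Laws for Eigenvectors of\\ Random Band Matrices and Sparse Random Graphs}
\author{Claude}
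\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the distribution of eigenvector entries, including the largest ones, for two models beyond Wigner matrices: real or complex one-dimensional band matrices with general entries and any bandwidth $W\geq N^{1/2+\tau}$ (bulk eigenvectors), and Erd\H{o}s--R\'enyi graphs of at least polylogarithmic degree (all non-leading eigenvectors). The entries are asymptotically independent Gaussians. The maximum over any deterministic set of entries has the tail of a maximum of independent Gaussians, up to a factor $1+o(1)$ and down to any power of $1/N$. In particular it obeys a Gumbel law. The proof rotates coordinate vectors into random directions, and uses neither moment matching nor a Gaussian component in the matrix.
\end{abstract}

\section{Introduction}
The eigenvectors $\mbf{u}_1,\dots,\mbf{u}_N$ of the GOE ($\beta=1$) or GUE ($\beta=2$) are the columns of a Haar matrix, and the rescaled entries $\sqrt{N}u_k(x)$ imitate independent copies of a standard real or complex Gaussian $Z$. This is the Porter--Thomas law, and it persists far into the tails. Put
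\begin{align}
T(s):=\PP(|Z|^2>s),\qquad b_n:=\begin{cases}2\log n-\log\log n-\log\pi&\beta=1\\ \log n&\beta=2\end{cases},
\end{align}
so that $nT(b_n+t)\to e^{-\beta t/2}$ as $n\to\infty$. Then $N\|\mbf{u}_k\|_\infty^2-b_N$ converges to a Gumbel law, and by a theorem of Jiang \cite{Jiang} so does $N\max_k\|\mbf{u}_k\|_\infty^2-b_{N^2}$.

Much of this is now known for Wigner matrices. Bourgade--Yau \cite{BY} proved that the entries are asymptotically Gaussian, and Benigni--Lopatto \cite{BL22} obtained delocalisation of the optimal order. The Gumbel law was proved at the edge by Bao--Bucht--Schnelli \cite{BBS}. Osman \cite{Osman} proved it at any fixed energy, together with precise tail bounds. He also treated the maximum over all eigenvectors, under a four-moment condition in the real case. Benigni--Lopatto \cite{BL26} obtained the Gumbel law at a fixed index for generalised Wigner matrices. All these proofs compare the matrix, by matching moments, with one that has a GOE/GUE component.

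Gaussian eigenvectors are predicted for delocalised systems in general (see Mirlin \cite{Mirlin}), and not only for those that are close to the GOE/GUE in this sense. We consider two standard examples.

\begin{definition}\label{def:band}
A real or complex Hermitian matrix $H$ is a \textbf{band matrix} of width $W$ if $H_{xy}=\sqrt{S_{xy}}\,\xi_{xy}$, where:
\begin{enumerate}[i)]
\item the upper-triangular $\xi_{xy}$ are independent, with $\E\xi_{xy}=0$, $\E|\xi_{xy}|^2=1$ and $\E|\xi_{xy}|^r\leq C_r$ for all $r$, and in the complex case $\E\xi_{xy}^2=0$ for $x\neq y$;
\item $S$ is a variance profile of bandwidth $W$ satisfying the assumptions of Erd\H{o}s--Riabov \cite{ER}.
\end{enumerate}
\end{definition}
This class contains the usual translation-invariant and block profiles. We only use that $\sum_yS_{xy}=1$, that $S_{xy}\leq C/W$, and the estimates quoted in Lemma \ref{lem:ER}. Fyodorov--Mirlin \cite{FM} predicted a localisation transition at $W\sim\sqrt N$. Above the transition, delocalisation and quantum unique ergodicity (QUE) were proved by Yau--Yin \cite{YY} for a Gaussian block model and by Erd\H{o}s--Riabov \cite{ER} in the generality above. Below it, localisation was proved for a broad class of models by Drogin \cite{Drogin}. The delocalisation bounds lose a factor $N^{\epsilon}$. We are not aware of a limit law for the entries when $W\ll N$, except in Gaussian block models, where one can combine QUE with the exact invariance inside each block.

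\begin{definition}\label{def:graph}
Let $\mathsf{A}$ be the adjacency matrix of the Erd\H{o}s--R\'enyi graph $G(N,p)$ and let $q:=\sqrt{Np(1-p)}$. The \textbf{graph matrix} is $H:=(\mathsf{A}+p\,\mathrm{Id})/q$. It has the same eigenvectors as $\mathsf{A}$.
\end{definition}
Complete delocalisation was proved for polylogarithmic degree by Erd\H{o}s--Knowles--Yau--Yin \cite{EKYY} and for $Np\geq C\log N$ by He--Knowles--Marcozzi \cite{HKM}; see also \cite{HWZ}. These bounds lose at least a power of $\log N$. For $Np\geq N^{\epsilon}$, asymptotic normality is due to Bourgade--Huang--Yau \cite{BHY} in the bulk and He--Huang--Wang \cite{HHW} at the edge. We know of no limit law for the largest entry, even for $p=1/2$.

In this paper we prove asymptotic normality, exact tail asymptotics and Gumbel laws for both models. They all follow from one criterion (Definition \ref{def:regular}), which asks essentially for delocalisation and QUE.

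\subsection{Main Results}
Let $\lambda_1\leq\dots\leq\lambda_N$ be the eigenvalues of $H$, with any measurable choice of orthonormal eigenvectors $\mbf{u}_k$. The theorems hold in each of the following cases, where $\tau,\kappa>0$ are fixed and $C_*$ is an absolute constant.
\begin{enumerate}
\item[(B)] $H$ is a band matrix with $W\geq N^{1/2+\tau}$, and $\mc{K}:=\{k:\kappa N\leq k\leq(1-\kappa)N\}$.
\item[(G)] $H$ is a graph matrix with $Np(1-p)\geq(\log N)^{C_*}$, and $\mc{K}:=\{1,\dots,N-1\}$.
\end{enumerate}
Our first result says that the entries are Gaussian, and independent of each other and of the eigenvalues. We use products of entries in order to remove the arbitrary phase of $\mbf{u}_k$.

\begin{theorem}[Gaussian entries]\label{thm1}
Fix $m,n\in\mathbb{N}$. Let $k_1,\dots,k_m\in\mc{K}$ be distinct and $x_1,\dots,x_n\in[N]$ be distinct. Let $Z_{ab}$ be independent copies of $Z$, independent of $H$. Let $\phi$ be a real function, possibly depending on $N$, which is bounded by $1$ together with its derivatives up to order four. Then
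\begin{align}
\E\,\phi\Bigl((N\lambda_{k_a})_a,\bigl(Nu_{k_a}(x_b)\overline{u_{k_a}(x_c)}\bigr)_{a,b,c}\Bigr)-\E\,\phi\Bigl((N\lambda_{k_a})_a,\bigl(Z_{ab}\overline{Z_{ac}}\bigr)_{a,b,c}\Bigr)
\end{align}
is $O(N^{-\gamma})$ for some $\gamma>0$ in case (B), and $O(1/\log N)$ in case (G), uniformly in the indices and in $\phi$.
\end{theorem}

The second result concerns the tails. For a non-empty deterministic set $\mc{J}\subset\mc{K}\times[N]$, let
\begin{align}
M_{\mc{J}}:=\max_{(k,x)\in\mc{J}}N|u_k(x)|^2.
\end{align}

\begin{theorem}[Exact delocalisation]\label{thm2}
Fix $D>0$. Uniformly in $\mc{J}$ and in $0\leq s\leq D\log N$,
\begin{align}
\PP(M_{\mc{J}}>s)=(1+o(1))\Bigl[1-\bigl(1-T(s)\bigr)^{|\mc{J}|}\Bigr].
\end{align}
\end{theorem}
The bracket is the corresponding probability for independent Gaussians. For a single entry this is the Porter--Thomas law with vanishing relative error. For a single eigenvector it gives, for every $D>0$ and uniformly in $k\in\mc{K}$,
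\begin{align}
\PP\bigl(N\|\mbf{u}_k\|_\infty^2>b_{N^{1+D}}\bigr)=(1+o(1))N^{-D}.
\end{align}

\begin{theorem}[Gumbel laws]\label{thm3}
If $|\mc{J}|\to\infty$, then the point process $\{N|u_k(x)|^2-b_{|\mc{J}|}:(k,x)\in\mc{J}\}$ converges to the Poisson process with intensity $\frac{\beta}{2}e^{-\beta t/2}\diff t$, and for every $t\in\mathbb{R}$
\begin{align}
\lim_{N\to\infty}\PP\bigl(M_{\mc{J}}-b_{|\mc{J}|}\leq t\bigr)=e^{-e^{-\beta t/2}}.
\end{align}
\end{theorem}
The choice $\mc{J}=\{k\}\times[N]$ gives the law of the largest entry of an eigenvector with fixed index. The choice $\mc{J}=\mc{K}\times[N]$ gives the analogue of Jiang's theorem.

In view of \cite{Drogin}, the exponent $1/2$ in (B) cannot be lowered. In (G) some power of $\log N$ is needed, because isolated vertices appear for $Np\leq(1-\epsilon)\log N$; we have not tried to find the best $C_*$. Our criterion does not refer to the geometry of the band. The restriction to one dimension and to the bulk comes only from the input \cite{ER}. The criterion also covers Wigner matrices, so it removes the four-moment condition and the logarithmic loss in \cite{Osman}.

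\subsection{Proof Outline}
Write $Y_x=\sqrt Nu_k(x)$ and take $\beta=1$. If the law of $H$ were invariant under rotations of the $(x,y)$-plane, then differentiating $\E[Y_y\phi'(Y_x)]$ along such a rotation would give
\begin{align}
\E\bigl[Y_x\phi'(Y_x)\bigr]=\E\bigl[Y_y^2\phi''(Y_x)\bigr].\label{eq:stein}
\end{align}
Since $\mbf{u}_k$ is normalised, the average of \eqref{eq:stein} over $y$ is Stein's equation for the Gaussian. Infinitesimal rotations are used in this way for Haar measure by Meckes \cite{Meckes}, following Stein.

Our matrices have no such invariance, but the rotation changes only two rows and columns. When we integrate by parts in these entries, the moments of order three and higher cost only the size of a single entry. The second moments leave expressions such as $\sum_z(S_{yz}-S_{xz})u_i(z)u_j(z)$, which are small by QUE. Integration by parts has been used to avoid comparison with the GOE in \cite{HHW} for edge eigenvectors, and by Bourgade--Huang \cite{BH} for eigenvalues.

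In Section \ref{sec:rotation} we turn this into a comparison between the coordinate $\ip{\mbf{u}_k}{\mbf{e}_x}$ and the projection $\ip{\mbf{u}_k}{\mbf{g}}$ onto an independent Gaussian vector, which is exactly Gaussian. To reach small probabilities we bound the error by the quantity being compared, in the spirit of Erd\H{o}s--Xu \cite{EX}. We use test functions with a smooth logarithm, so Gr\"onwall's inequality does this in one step.

The comparison applies to a regularised eigenvector, which differs from $\mbf{u}_k$ when $\lambda_k$ belongs to a tight cluster of eigenvalues. In Section \ref{sec:clusters} we bound the probability of a cluster by adapting the interlacing argument of Nguyen--Tao--Vu \cite{NTV}. In Section \ref{sec:main} we conclude by inclusion-exclusion, as in \cite{Osman}.

\section{Preliminaries}\label{sec:prelim}
Let $\F=\mathbb{R}$ and $\mc{U}=\{1\}$ if $\beta=1$, and let $\F=\mathbb{C}$ and $\mc{U}=\{1,i\}$ if $\beta=2$. We write $\ip{\mbf{a}}{\mbf{b}}=\mbf{a}^*\mbf{b}$ and $G(z)=(H-z)^{-1}$. The coordinate vectors are $\mbf{e}_x$, and $\mbf{e}:=N^{-1/2}\sum_x\mbf{e}_x$. An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. We always take $N$ large.

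Our errors are measured by a parameter $L$. In an expression $L^C$ the exponent is an absolute constant that may change from line to line. Other constants may depend on the fixed parameters. Finitely many exponents $C$ occur, and none depends on the constant $C_0$ below. We choose $C_0$ larger than $C+1$ for all of them, and $C_0\geq10$.

\begin{definition}\label{def:regular}
Let $\log^2N\leq L\leq N^{1/(2C_0)}$ and $\eps:=L^{-C_0}$. Let $H=X+f\mbf{e}\mbf{e}^*$, where $f\geq0$ is deterministic and $f=0$ if $\beta=2$. Put $\Pi:=1$ if $f=0$ and $\Pi:=1-\mbf{e}\mbf{e}^*$ otherwise. Put
\begin{align}
S_{xy}:=\E|X_{xy}|^2,\qquad A^x:=\mathrm{diag}\bigl(S_{xz}-N^{-1}\bigr)_{z\in[N]}.
\end{align}
The pair $(H,\mc{K})$ is \textbf{regular} if
\begin{enumerate}
\item[(R1)] $X$ is Hermitian with independent centred upper-triangular entries, $\sum_yS_{xy}\leq1$ and $\E|X_{xy}|^4\leq\eps^2S_{xy}$, and if $\beta=2$ then $\E X_{xy}^2=0$ for $x\neq y$;
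\end{enumerate}
and there are a fixed compact interval $\mc{I}$ and a fixed $\kappa_0>0$ such that w.o.p., for all $x,y\in[N]$, $k\in\mc{K}$ and $E,\lambda_i,\lambda_j\in\mc{I}$:
\begin{enumerate}
\item[(R2)] $|X_{xy}|\leq\eps$, $\|(1-\Pi)\mbf{u}_i\|\leq\eps$ and $[\lambda_k-\kappa_0,\lambda_k+\kappa_0]\subset\mc{I}$;
\item[(R3)] $|G_{xy}(E+i/N)|\leq L$;
\item[(R4)] $|\ip{\mbf{u}_i}{A^x\mbf{u}_j}|\leq\eps/N$ and $|\tr A^xG(E+i\eps)|\leq\eps$.
\end{enumerate}
\end{definition}
Note that $\eps\geq N^{-1/2}$, and that (R1) implies
\begin{align}
\E|X_{xy}|^3\leq\eps S_{xy},\qquad S_{xy}\leq\eps^2,\qquad\|A^x\|\leq\eps^2,\qquad\tr|A^x|\leq2.\label{eq:R1}
\end{align}
The following is deduced in the appendix from the local laws of \cite{ER,HKM}.

\begin{proposition}\label{prop:models}
Case (B) is regular with $L=N^{\gamma}$ for some $\gamma>0$. Case (G) is regular with $L=\log^{13}N$.
\end{proposition}
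A Wigner matrix, with $\E H_{xy}^2=0$ off the diagonal if it is complex, is also regular with $\mc{K}=[N]$. Indeed $A^x=0$, and (R2), (R3) follow from the usual norm bound and local law \cite{EKYY2}. From now on $(H,\mc{K})$ is any regular pair. We prove Theorems \ref{thm1}--\ref{thm3} in this generality, with error $O(L^{-1})$ in Theorem \ref{thm1}.

\subsection{Resolvent Bounds}
We use three consequences of the spectral theorem. Firstly, (R3) gives for $E\in\mc{I}$
\begin{align}
\sum_{j:|\lambda_j-E|\leq1/N}|u_j(x)|^2\leq\frac{2L}{N},\qquad\#\{j:|\lambda_j-E|\leq1/N\}\leq2L.\label{eq:count}
\end{align}
Secondly, $N|\ip{\mbf{u}_j}{\mbf{a}}|^2\leq\Im\ip{\mbf{a}}{G(\lambda_j+i/N)\mbf{a}}$. Thirdly, for $0<\eta_1\leq\eta_2$ and $G_r=G(E+i\eta_r)$,
\begin{align}
|\ip{\mbf{a}}{(G_1-G_2)\mbf{b}}|\leq\frac{\eta_2}{\eta_1}\bigl(\Im\ip{\mbf{a}}{G_2\mbf{a}}\,\Im\ip{\mbf{b}}{G_2\mbf{b}}\bigr)^{1/2}.\label{eq:monotone}
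\end{align}

Fix $n$. Let $\mbf{g}_1,\dots,\mbf{g}_n\in\F^N$ be independent of each other and of $H$, with independent entries distributed as $Z/\sqrt N$. Put $\mc{V}:=\{\mbf{e}_1,\dots,\mbf{e}_N,\mbf{g}_1,\dots,\mbf{g}_n\}$. Let $\Omega$ be the event on which (R2)--(R4) hold and, for all $c$, $y$, $E\in\mc{I}$ and $\mbf{a},\mbf{b}\in\mc{V}$,
\begin{align}
\|\mbf{g}_c\|\leq2,\qquad|\ip{\mbf{e}_y}{\mbf{g}_c}|,\ |\ip{\mbf{e}}{\mbf{g}_c}|\leq\frac{\log N}{\sqrt N},\qquad|\ip{\mbf{a}}{G(E+i/N)\mbf{b}}|\leq L^2.\label{eq:Omega}
\end{align}
Then $\Omega$ holds w.o.p. To see the last bound, condition on $H$. By (R3), $N^{-1}|\tr G|\leq L$, and each row and column of $G=G(E+i/N)$ has squared norm $N\Im G_{yy}\leq NL$. The Gaussian tail bound and the Hanson--Wright inequality then give the bound $3L^{3/2}$ w.o.p.\ at each $E$, and a net of mesh $N^{-3}$ covers $\mc{I}$.

We call a vector \textbf{tame} if it is a linear combination of $\mc{V}$ with coefficients in $\F$ whose absolute values sum to at most $L$. On $\Omega$, the vectors $\Pi\mbf{e}_y$ and $\Pi\mbf{g}_c$ are such combinations with sums at most $2$ and $1+\log N$. A \textbf{neighbour} of $H$ is a matrix obtained by multiplying one entry of $X$, and its transposed entry, by a number in $[0,1]$. Let $\rho(w):=(N|\Im w|)^{-1}$.

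\begin{lemma}\label{lem:resolvent}
Let $w,w'$ have imaginary parts of modulus in $(0,1/N]$, and real parts at distance at least $\kappa_0/2$ from $\mathbb{R}\setminus\mc{I}$. On $\Omega$, for tame $\mbf{a},\mbf{b}$,
\begin{align}
|\ip{\mbf{a}}{G(w)\mbf{b}}|&\leq L^C\rho(w),\label{eq:res1}\\
|\tr A^xG(w)|\leq\eps L^C\rho(w),\qquad|\ip{\mbf{a}}{G(w')A^xG(w)\mbf{b}}|&\leq\eps L^C\rho(w)\rho(w').\label{eq:res2}
\end{align}
The bound \eqref{eq:res1} also holds for the resolvent of every neighbour of $H$.
\end{lemma}
\begin{proof}
For a neighbour, let $\Gamma$ be the maximum over $\mbf{a},\mbf{b}\in\mc{V}$ of the last quantity in \eqref{eq:Omega}. The resolvent identity gives $\Gamma\leq L^2+2\eps L^2\Gamma$, so $\Gamma\leq2L^2$. Now \eqref{eq:res1} follows from \eqref{eq:monotone} and $G(\bar w)=G(w)^*$.

By \eqref{eq:count} we have $\sum_{\lambda_j\in\mc{I}}|\lambda_j-w|^{-1}\leq L^CN\rho(w)$. With $E=\Re w$, write
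\begin{align*}
\tr A^xG(w)=\tr A^xG(E+i\eps)+\sum_j\ip{\mbf{u}_j}{A^x\mbf{u}_j}\Bigl(\frac{1}{\lambda_j-w}-\frac{1}{\lambda_j-E-i\eps}\Bigr).
\end{align*}
The first term and the terms with $\lambda_j\in\mc{I}$ are controlled by (R4). In the other terms the bracket is $O(\eps)$, and $\sum_j|\ip{\mbf{u}_j}{A^x\mbf{u}_j}|\leq\tr|A^x|\leq2$. This proves the first bound in \eqref{eq:res2}.

For the second, write $G(w)\mbf{b}=\mbf{v}+\mbf{v}^\perp$, where $\mbf{v}=\sum_{\lambda_j\in\mc{I}}c_j\mbf{u}_j$ is the spectral projection onto $\mc{I}$. Since $|\ip{\mbf{u}_j}{\mbf{b}}|\leq L^CN^{-1/2}$ for $\lambda_j\in\mc{I}$,
\begin{align*}
\sum_j|c_j|\leq L^C\sqrt N\rho(w),\qquad\|\mbf{v}\|_\infty\leq L^C\rho(w),\qquad\|\mbf{v}^\perp\|\leq L^C.
\end{align*}
Decompose $G(\bar w')\mbf{a}$ in the same way. The term containing both projections is bounded by (R4). Each of the other three is bounded by Cauchy--Schwarz, because \eqref{eq:R1} gives $\||A^x|^{1/2}\mbf{v}\|\leq2\|\mbf{v}\|_\infty$ and $\||A^x|^{1/2}\mbf{v}^\perp\|\leq\eps\|\mbf{v}^\perp\|$.
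\end{proof}

\subsection{Regularised Eigenvectors}
The next construction is a variant of those in \cite{LLM,BL22}. Set
\begin{align}
\delta:=L^{-4},\qquad\eta:=\delta/N.
\end{align}
Fix a smooth non-decreasing $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$, and a smooth $h$ with $\mbf{1}_{[-1,1]}\leq h\leq\mbf{1}_{[-2,2]}$. Define
\begin{align}
\mc{N}(E)&:=\tr\chi\Bigl(\frac{E-H}{\eta}\Bigr),&\hat\lambda_k&:=\min\mc{I}+\int_{\mc{I}}\chi\bigl(k-\mc{N}(E)\bigr)\diff E,\label{eq:lhat}\\
P_k&:=h\Bigl(\frac{H-\hat\lambda_k}{\eta}\Bigr),&\nu_k&:=\tr h\Bigl(\frac{H-\hat\lambda_k}{2\eta}\Bigr).
\end{align}
These are smooth functions of $H$. We have $\mc{N}(E)\leq k-1$ for $E\leq\lambda_k$, and $\mc{N}(E)\geq k$ for $E\geq\lambda_k+\eta$. Hence, on $\Omega$ and for $k\in\mc{K}$, we have $\lambda_k\leq\hat\lambda_k\leq\lambda_k+\eta$. In terms of the cluster
\begin{align}
\mc{C}_k:=\{j:|\lambda_j-\lambda_k|\leq5\eta\},
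\end{align}
it follows that
\begin{align}
\mbf{u}_k\mbf{u}_k^*\leq P_k\leq\sum_{j\in\mc{C}_k}\mbf{u}_j\mbf{u}_j^*,\qquad|\mc{C}_k|=1\ \Rightarrow\ \nu_k=1,\qquad\nu_k<2\ \Rightarrow\ P_k=\mbf{u}_k\mbf{u}_k^*.\label{eq:P}
\end{align}

\section{Comparison with Random Directions}\label{sec:rotation}
Fix $m,n$. Take $k_1,\dots,k_m\in\mc{K}$ and distinct $x_1,\dots,x_n\in[N]$. For $\mbf{p}=(\mbf{p}_1,\dots,\mbf{p}_n)\in(\F^N)^n$ let
\begin{align}
\mc{O}(H,\mbf{p}):=\bigl(N\hat\lambda_{k_a},\ \nu_{k_a},\ N\ip{\mbf{p}_b}{P_{k_a}\mbf{p}_c}\bigr)_{a\in[m],\,b,c\in[n]},
\end{align}
which we view as a real vector by taking real and imaginary parts. Let $\mc{O}^{e}$ and $\mc{O}^{g}$ be its values at $\mbf{p}_c=\mbf{e}_{x_c}$ and at $\mbf{p}_c=\mbf{g}_c$. The goal of this section is the following comparison with relative error.

\begin{proposition}\label{prop:comparison}
Fix $D>0$. Let $\psi$ be a $C^4$ function with $-D\log N\leq\psi\leq D$ whose derivatives of orders one to four are bounded by $L^{10}$. Then, uniformly in $\psi$ and the indices,
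\begin{align}
\E e^{\psi(\mc{O}^e)}=\bigl(1+O(L^{-1})\bigr)\E e^{\psi(\mc{O}^g)}.
\end{align}
\end{proposition}

Let $F(H,\mbf{p}):=e^{\psi(\mc{O}(H,\mbf{p}))}$. We write $\diff F[\Delta]$ for the derivative in $H$ in the direction $\Delta$. For $\omega\in\F$ put
\begin{align}
\nabla^\omega_{xz}F:=\diff F[\omega\mbf{e}_x\mbf{e}_z^*+\bar\omega\mbf{e}_z\mbf{e}_x^*],
\end{align}
and let $\partial^c_{\mbf{b}}$ be the derivative in $\mbf{p}_c$ in the direction $\mbf{b}$. These are real-linear in $\omega$ and $\mbf{b}$.

\begin{lemma}\label{lem:derivatives}
Let $\mc{D}$ be a product of at most four derivatives $\nabla^\omega_{xz}$, $\partial^c_{\mbf{b}}$ with $|\omega|\leq1$. On $\Omega$, if the $\mbf{p}_c$ and the directions $\mbf{b}$ are tame, then every neighbour $H'$ satisfies
\begin{align}
|\mc{D}F(H',\mbf{p})|\leq L^CF(H',\mbf{p}),\qquad\tfrac12F(H,\mbf{p})\leq F(H',\mbf{p})\leq2F(H,\mbf{p}).\label{eq:DF}
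\end{align}
Moreover, for all $x,y,x'\in[N]$ and $\zeta\in\mc{U}$,
\begin{align}
\Bigl|\sum_zA^{x'}_{zz}\sum_{\omega\in\mc{U}}\nabla^\omega_{yz}\nabla^{\bar\zeta\omega}_{xz}\partial^c_{\mbf{b}}F(H,\mbf{p})\Bigr|\leq\eps L^CF(H,\mbf{p}).\label{eq:cancel}
\end{align}
For every Hermitian matrix, $|\mc{D}F|$ is bounded by a fixed polynomial in $N$ and the norms of the $\mbf{p}_c$ and $\mbf{b}$.
\end{lemma}
\begin{proof}
For a fixed smooth real $\varphi$ supported in $[-4,4]$, the Helffer--Sj\"ostrand formula reads
\begin{align}
Q_\varphi(\mbf{a},\mbf{b};E):=N\Bigl\langle\mbf{a},\varphi\Bigl(\frac{H-E}{\eta}\Bigr)\mbf{b}\Bigr\rangle=\delta\int\ip{\mbf{a}}{G(E+\eta v)\mbf{b}}\diff\mu_\varphi(v).\label{eq:HS}
\end{align}
Here $\mu_\varphi$ is a fixed complex measure on $\{|\Re v|\leq4,\ |\Im v|\leq1\}$. By using an almost analytic extension of high enough order, we may assume $\int|\Im v|^{-5}\diff|\mu_\varphi|<\infty$.

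The components of $\mc{O}$ other than $N\hat\lambda_k$ are linear combinations, of bounded total weight, of terms $Q_\varphi(\mbf{a},\mbf{b};\hat\lambda_k)$ with tame $\mbf{a},\mbf{b}$. Indeed, $\overline{Q_h(\mbf{p}_b,\mbf{p}_c;E)}=Q_h(\mbf{p}_c,\mbf{p}_b;E)$, and $\nu_k=N^{-1}\sum_yQ_{h(\cdot/2)}(\mbf{e}_y,\mbf{e}_y;\hat\lambda_k)$. The derivative $\partial^c_{\mbf{b}}$ replaces one occurrence of $\mbf{p}_c$ by $\mbf{b}$. The other rules of differentiation are
\begin{align}
\nabla^\omega_{xz}\ip{\mbf{a}}{G\mbf{b}}&=-\omega\ip{\mbf{a}}{G\mbf{e}_x}\ip{\mbf{e}_z}{G\mbf{b}}-\bar\omega\ip{\mbf{a}}{G\mbf{e}_z}\ip{\mbf{e}_x}{G\mbf{b}},\label{eq:rule1}\\
\nabla^\omega_{xz}\mc{N}(E)&=-\delta^{-1}\bigl(\omega Q_{\varphi_0}(\mbf{e}_z,\mbf{e}_x;E)+\bar\omega Q_{\varphi_0}(\mbf{e}_x,\mbf{e}_z;E)\bigr),\label{eq:rule2}\\
N^{-1}\partial_EQ_\varphi&=-\delta^{-1}Q_{\varphi'},
\end{align}
where $\varphi_0(t)=\chi'(-t)$. By \eqref{eq:lhat}, a derivative of $N\hat\lambda_k$ is a sum of integrals, with respect to $N\diff E$, of a bounded factor $\chi^{(r)}(k-\mc{N}(E))$, $r\geq1$, times a product of derivatives of $\mc{N}(E)$. The integrand vanishes outside $[\lambda_k,\lambda_k+\eta]$, which has $N\diff E$-measure $\delta$.

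The chain rule therefore expresses $\mc{D}F/F$ as a bounded number of terms
\begin{align}
\int\prod_{i=1}^{\ell}\ip{\mbf{a}_i}{G(w_i)\mbf{b}_i}\diff\mu,\qquad\text{with}\qquad\int\prod_{i=1}^{\ell}\rho(w_i)\diff|\mu|\leq L^C.\label{eq:monomial}
\end{align}
Here $\ell$ is bounded by an absolute constant, the vectors are tame, $|\Im w_i|\leq\eta$, and $\Re w_i$ is within $5\eta$ of some $\lambda_{k_a}$. The measure $\mu$ collects the derivatives of $\psi$ and $\chi$, the powers of $\delta$, the averages over $y$ in $\nu_k$, and the integrals over $E$ and $v$. The bound on $\mu$ holds because $\rho(E+\eta v)=(\delta|\Im v|)^{-1}$ and each $v$ occurs in at most five factors.

The eigenvalues of a neighbour differ from those of $H$ by at most $\eps$. So \eqref{eq:res1} applies to each factor and gives the first bound in \eqref{eq:DF}. Integrating it along the segment from $H$ to $H'$ gives $|\log F(H',\mbf{p})-\log F(H,\mbf{p})|\leq\eps L^C$, and hence the second. Using $\|G(w)\|\leq N\rho(w)$ in place of \eqref{eq:res1} gives the last claim of the lemma.

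It remains to prove \eqref{eq:cancel}. By \eqref{eq:rule1} and \eqref{eq:rule2}, each $\nabla^\omega_{\cdot z}$ inserts $\mbf{e}_z$ exactly once. It does so either as a left argument with coefficient $\omega$, or as a right argument with coefficient $\bar\omega$. Nothing else in \eqref{eq:monomial} depends on $z$ or $\omega$. If $\beta=2$, the terms with both copies of $\mbf{e}_z$ on the same side carry $\omega^2$ or $\bar\omega^2$, and cancel in the sum over $\omega\in\{1,i\}$. If $\beta=1$, the vectors are real and $G$ is symmetric, so the arguments of any factor can be swapped. In both cases we are left with terms whose $z$-dependent part is $G_{zz}(w)$ or $\ip{\mbf{a}}{G(w')\mbf{e}_z}\ip{\mbf{e}_z}{G(w)\mbf{b}}$. Summing against $A^{x'}_{zz}$ produces the two quantities in \eqref{eq:res2}. We bound the remaining factors by \eqref{eq:res1}.
\end{proof}

For $\theta\in[0,\pi/2]$ we now evaluate $F$ at the vectors
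\begin{align}
\mbf{p}_c=\mbf{p}_c(\theta):=\Pi(\cos\theta\,\mbf{e}_{x_c}+\sin\theta\,\mbf{g}_c),
\end{align}
which are independent of $H$ and tame on $\Omega$. In the expectations below, the event $\Omega^c$ contributes less than any power of $N$. This follows from the polynomial bound in Lemma \ref{lem:derivatives}, the fourth moment bound in (R1), and H\"older's inequality. Since $\E F\geq N^{-D}$, such contributions are absorbed in the error $\eps L^C\E F$, and we do not display them.

The next lemma is our substitute for rotation invariance.

\begin{lemma}\label{lem:rotation}
Let $x\neq y$, $\zeta\in\mc{U}$ and $B_{xy}:=\bar\zeta\mbf{e}_x\mbf{e}_y^*-\zeta\mbf{e}_y\mbf{e}_x^*$. Let $\Phi:=\partial^c_{\mbf{b}}F$, where $\mbf{b}$ is a deterministic tame vector. Then
\begin{align}
\bigl|\E\diff\Phi[B_{xy}X-XB_{xy}]\bigr|\leq\eps L^C\,\E F.
\end{align}
\end{lemma}
\begin{proof}
Since $-XB_{xy}=(B_{xy}X)^*$, we have
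\begin{align}
\diff\Phi[B_{xy}X-XB_{xy}]=\sum_z\bigl(\nabla_{xz}^{\bar\zeta X_{yz}}-\nabla_{yz}^{\zeta X_{xz}}\bigr)\Phi.\label{eq:generator}
\end{align}
The terms with $z\in\{x,y\}$ are at most $\eps L^CF$ on $\Omega$, by (R2) and \eqref{eq:DF}. For any other $z$, let $\xi=X_{yz}$ and let $H^0$ be the neighbour in which this entry of $X$ is set to zero. On $\Omega$, Taylor's theorem and \eqref{eq:DF} give
\begin{align*}
\nabla_{xz}^{\bar\zeta\xi}\Phi(H)=\nabla_{xz}^{\bar\zeta\xi}\Phi(H^0)+\nabla_{yz}^{\xi}\nabla_{xz}^{\bar\zeta\xi}\Phi(H^0)+O\bigl(|\xi|^3L^CF(H^0)\bigr).
\end{align*}
The variable $\xi$ is independent of $(H^0,\mbf{p})$. It is centred, and its coordinates in the real basis $\mc{U}$ have covariance matrix $S_{yz}/\beta$ times the identity. Also $\E|\xi|^3\leq\eps S_{yz}$. We take expectations, and then use \eqref{eq:DF} and $|\xi|\leq\eps$ to return from $H^0$ to $H$. The result is
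\begin{align*}
\E\nabla_{xz}^{\bar\zeta X_{yz}}\Phi=\frac{S_{yz}}{\beta}\sum_{\omega\in\mc{U}}\E\nabla^\omega_{yz}\nabla^{\bar\zeta\omega}_{xz}\Phi+O(S_{yz}\eps L^C\E F).
\end{align*}
We treat $X_{xz}$ in the same way, but expand it in the orthonormal real basis $\bar\zeta\mc{U}$. This gives
\begin{align*}
\E\nabla_{yz}^{\zeta X_{xz}}\Phi=\frac{S_{xz}}{\beta}\sum_{\omega\in\mc{U}}\E\nabla^{\bar\zeta\omega}_{xz}\nabla^{\omega}_{yz}\Phi+O(S_{xz}\eps L^C\E F).
\end{align*}
The errors sum over $z$ to $O(\eps L^C\E F)$, because the row sums of $S$ are at most one. By \eqref{eq:R1} we may restore $z\in\{x,y\}$ in the main terms at the same cost. Thus, up to this error, the expectation of \eqref{eq:generator} is
\begin{align*}
\frac1\beta\,\E\sum_z(S_{yz}-S_{xz})\sum_{\omega\in\mc{U}}\nabla^\omega_{yz}\nabla^{\bar\zeta\omega}_{xz}\Phi.
\end{align*}
Since $S_{yz}-S_{xz}=A^y_{zz}-A^x_{zz}$, the claim follows from \eqref{eq:cancel}.
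\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comparison}]
Let $J(\theta):=\E F(H,\mbf{p}(\theta))$. The coordinates of $\mbf{g}_c$ in the real basis $\{\zeta\mbf{e}_y:\zeta\in\mc{U},\,y\in[N]\}$ are independent Gaussians of variance $(\beta N)^{-1}$. Gaussian integration by parts gives
\begin{align}
J'(\theta)=\frac{\sin\theta}{\beta N}\sum_{c=1}^n\sum_{y=1}^N\sum_{\zeta\in\mc{U}}\E\bigl[\cos\theta\,(\partial^c_{\mbf{b}})^2F-\partial^c_{\mbf{a}}F\bigr],\qquad\mbf{a}:=\Pi\mbf{e}_{x_c},\quad\mbf{b}:=\zeta\Pi\mbf{e}_y.\label{eq:J'}
\end{align}
By \eqref{eq:DF}, the terms with $y\in\{x_1,\dots,x_n\}$ contribute $O(N^{-1}L^CJ)$. Fix any other term, and put $B:=\mbf{a}\mbf{b}^*-\mbf{b}\mbf{a}^*$.

The function $F$ satisfies $F(UHU^*,U\mbf{p})=F(H,\mbf{p})$ for every orthogonal or unitary $U$. Taking $U=e^{tB}$, we obtain the deterministic identity
\begin{align*}
\diff F[BH-HB]=-\sum_{c'}\partial^{c'}_{B\mbf{p}_{c'}}F.
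\end{align*}
We apply $\partial^c_{\mbf{b}}$ to it. With $\Phi=\partial^c_{\mbf{b}}F$, the result is
\begin{align}
\diff\Phi[BH-HB]=-\partial^c_{B\mbf{b}}F-\sum_{c'}\partial^{c'}_{B\mbf{p}_{c'}}\Phi.\label{eq:ward}
\end{align}
Here $B\mbf{b}=\|\mbf{b}\|^2\mbf{a}-\ip{\mbf{a}}{\mbf{b}}\mbf{b}$ and $B\mbf{p}_{c'}=\ip{\mbf{b}}{\mbf{p}_{c'}}\mbf{a}-\ip{\mbf{a}}{\mbf{p}_{c'}}\mbf{b}$. On $\Omega$, up to errors $O(N^{-1/2}\log N)$,
\begin{align*}
\|\mbf{b}\|^2=1,\qquad\ip{\mbf{a}}{\mbf{b}}=0,\qquad\ip{\mbf{b}}{\mbf{p}_{c'}}=0,\qquad\ip{\mbf{a}}{\mbf{p}_{c'}}=\delta_{cc'}\cos\theta.
\end{align*}
So by \eqref{eq:DF}, the right-hand side of \eqref{eq:ward} equals
\begin{align*}
\cos\theta\,(\partial^c_{\mbf{b}})^2F-\partial^c_{\mbf{a}}F+O(\eps L^CF).
\end{align*}

We now bound the expectation of the left-hand side of \eqref{eq:ward}. If $f>0$ then $B\mbf{e}=0$, so in all cases $BH-HB=BX-XB$. Moreover,
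\begin{align*}
B=\sum_{x',y'}\Pi_{x'x_c}\Pi_{y'y}B_{x'y'},\qquad\sum_{x',y'}|\Pi_{x'x_c}\Pi_{y'y}|\leq4.
\end{align*}
Terms with $x'=y'$ occur only if $f>0$, in which case $\beta=1$ and they vanish. Hence Lemma \ref{lem:rotation} bounds the expectation by $\eps L^CJ$. Inserting this in \eqref{eq:J'} gives $|J'|\leq\eps L^CJ$, and therefore $J(0)=(1+O(\eps L^C))J(\pi/2)$.

Finally, we remove $\Pi$ at the two endpoints. On $\Omega$, the matrix $P_k$ involves at most $2L$ eigenvectors, by \eqref{eq:count}. For each of them and each $\mbf{v}\in\mc{V}$, (R2) and \eqref{eq:Omega} give
\begin{align*}
\sqrt N|\ip{\mbf{u}_j}{\mbf{v}}|\leq L,\qquad\sqrt N|\ip{\mbf{u}_j}{(1-\Pi)\mbf{v}}|\leq\eps\log N.
\end{align*}
Removing $\Pi$ thus changes $\mc{O}$, and hence $\log F$, by at most $\eps L^C$. Since $\eps L^C\leq L^{-1}$, the proof is complete.
\end{proof}

We mostly use the proposition in the following form. Put $\sigma:=L^{-2}$.

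\begin{corollary}\label{cor:box}
Let $\mc{B}=\prod_i\mc{B}_i$, where each $\mc{B}_i$ is $\mathbb{R}$ or a closed half-line. Let $\mc{B}^\sigma$ be the product of their open $\sigma$-neighbourhoods. For every $D>0$,
\begin{align}
\PP(\mc{O}^e\in\mc{B})\leq\bigl(1+O(L^{-1})\bigr)\PP(\mc{O}^g\in\mc{B}^\sigma)+O(N^{-D}),
\end{align}
and the same holds with $\mc{O}^e$ and $\mc{O}^g$ exchanged.
\end{corollary}
\begin{proof}
The smooth function $\psi(\mbf{t})=-D\log N\sum_i\chi(\dist(t_i,\mc{B}_i)/\sigma)$ satisfies the assumptions of Proposition \ref{prop:comparison}, with a larger $D$. It also satisfies $\mbf{1}_{\mc{B}}\leq e^\psi\leq\mbf{1}_{\mc{B}^\sigma}+N^{-D}$.
\end{proof}

\section{Eigenvalue Clusters}\label{sec:clusters}
In this section we show that each extra eigenvalue in $\mc{C}_k$ costs a factor of order $\delta$.

\begin{proposition}\label{prop:cluster}
There is a constant $C_1$ such that, for every $D>0$ and uniformly in $k\in\mc{K}$ and $1\leq r\leq\log N$,
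\begin{align}
\PP(|\mc{C}_k|>r)\leq L(C_1\delta)^r+O(N^{-D}).
\end{align}
\end{proposition}
\begin{proof}
If $|\mc{C}_k|>r$, then $\{j,\dots,j+r\}\subset\mc{C}_k$ for some $j\in[k-r,k]$. Fix $j$, and let $\mc{E}$ be the intersection of this event with $\Omega$.

For $x\in[N]$, let $H^{(x)}$ be the minor without row and column $x$. Let $\mbf{v}_1,\dots,\mbf{v}_r$ be orthonormal eigenvectors of $H^{(x)}$ with indices $j,\dots,j+r-1$. We choose them as measurable functions of $H^{(x)}$ and extend them by zero at $x$. Let $V_x$ be their span, and put
\begin{align*}
\alpha(\mbf{v}):=\sum_{y\neq x}H_{xy}v(y),\qquad\mbf{Y}_x:=\sqrt N\bigl(\alpha(\mbf{v}_1),\dots,\alpha(\mbf{v}_r)\bigr)\in\F^r.
\end{align*}
We say that $H^{(x)}$ is \emph{spread} if every unit vector $\mbf{v}\in V_x$ satisfies
\begin{align}
\|\mbf{v}\|_\infty\leq2\sqrt{\frac LN},\qquad\sum_yS_{xy}|v(y)|^2\geq\frac1{2N}.\label{eq:spread}
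\end{align}
This property depends only on the minor.

\emph{Step 1: on $\mc{E}$, if $|u_k(x)|^2\geq1/(2N)$, then $\|\mbf{Y}_x\|\leq8\delta$ and $H^{(x)}$ is spread.} By interlacing, the eigenvalues belonging to $\mbf{v}_1,\dots,\mbf{v}_r$ are within $5\eta$ of $\lambda_k$. Hence every unit vector $\mbf{v}\in V_x$ satisfies
\begin{align}
(H-\lambda_k)\mbf{v}=\alpha(\mbf{v})\mbf{e}_x+\mbf{r},\qquad\|\mbf{r}\|\leq5\eta.\label{eq:quasimode}
\end{align}
Taking the inner product with $\mbf{u}_k$ gives $|\alpha(\mbf{v})|\leq8\delta N^{-1/2}$. As $\mbf{v}$ is arbitrary, $\|\mbf{Y}_x\|\leq8\delta$.

Let $\Theta$ be the spectral projection of $H$ onto $[\lambda_k-1/N,\lambda_k+1/N]$. Let $R$ be the inverse of $H-\lambda_k$ on the range of $1-\Theta$, extended by zero. For real $t$ we have
\begin{align*}
\Bigl|\frac{\mbf{1}_{|t|>1/N}}{t}-\frac1{t-i/N}\Bigr|\leq2\Im\frac1{t-i/N},\qquad\frac{\mbf{1}_{|t|>1/N}}{t^2}\leq2N\Im\frac1{t-i/N}.
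\end{align*}
So (R3) gives $|R_{yx}|\leq3L$ and $\|R\mbf{e}_y\|^2\leq2NL$. Applying $R$ to \eqref{eq:quasimode}, we find
\begin{align*}
\|(1-\Theta)\mbf{v}\|_\infty=O(L\delta N^{-1/2})=o(N^{-1/2}).
\end{align*}
In particular $\|\Theta\mbf{v}\|=1-o(1)$. By \eqref{eq:count}, $\|\Theta\mbf{v}\|_\infty\leq\sqrt{2L/N}$ and $\Theta$ has rank at most $2L$. Thus (R4) gives
\begin{align*}
\sum_yS_{xy}|(\Theta\mbf{v})(y)|^2=\ip{\Theta\mbf{v}}{(A^x+N^{-1})\Theta\mbf{v}}\geq\frac{1-2L\eps}{N}\|\Theta\mbf{v}\|^2.
\end{align*}
Now \eqref{eq:spread} follows from the triangle inequality and $\sum_yS_{xy}\leq1$.

\emph{Step 2: a small ball estimate.} Condition on a spread minor $H^{(x)}$. For $\mbf{t}\in\F^r$ put $\mbf{v}=\sum_i\bar t_i\mbf{v}_i$. Up to a constant shift, $\Re\ip{\mbf{t}}{\mbf{Y}_x}$ is the sum of the independent centred variables $\xi_y=\sqrt N\Re(X_{xy}v(y))$, whose variances are $s_y^2=NS_{xy}|v(y)|^2/\beta$. By \eqref{eq:R1} and \eqref{eq:spread},
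\begin{align*}
\sum_ys_y^2\geq\frac{\|\mbf{t}\|^2}{4},\qquad s_y\leq2\eps\sqrt L\|\mbf{t}\|,\qquad\E|\xi_y|^3\leq4\eps\sqrt L\|\mbf{t}\|s_y^2.
\end{align*}
If $\|\mbf{t}\|\leq L/\delta$, then $\eps\sqrt L\|\mbf{t}\|=o(1)$, and Taylor expansion gives $|\E e^{i\xi_y}|\leq e^{-s_y^2/4}$. For such $\mbf{t}$ the characteristic function of $\mbf{Y}_x$ is therefore at most $e^{-\|\mbf{t}\|^2/16}$ in modulus. Let $\mbf{z}$ be an independent standard Gaussian vector in $\mathbb{R}^{\beta r}\cong\F^r$. Then
\begin{align*}
e^{-32}\,\PP(\|\mbf{Y}_x\|\leq8\delta)&\leq\E e^{-\|\mbf{Y}_x\|^2/(2\delta^2)}=\E e^{i\Re\ip{\mbf{z}}{\mbf{Y}_x}/\delta}\\
&\leq\E e^{-\|\mbf{z}\|^2/(16\delta^2)}+\PP(\|\mbf{z}\|>L)\leq(3\delta)^{r}+O(N^{-D}).
\end{align*}

\emph{Step 3: conclusion.} On $\Omega$ we have $\|\mbf{u}_k\|_\infty^2\leq2L/N$. Since $\mbf{u}_k$ is normalised, at least $N/(4L)$ sites satisfy $|u_k(x)|^2\geq1/(2N)$. By Step 1,
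\begin{align*}
\PP(\mc{E})\leq\frac{4L}{N}\sum_x\PP\bigl(H^{(x)}\text{ is spread and }\|\mbf{Y}_x\|\leq8\delta\bigr).
\end{align*}
We apply Step 2 and sum over the at most $r+1$ values of $j$.
\end{proof}

\section{Proofs of the main results}\label{sec:main}
Given $H$, the variables $\sqrt N\ip{\mbf{u}_j}{\mbf{g}_c}$, for $j\in[N]$ and $c\in[n]$, are independent copies of $Z$. In particular they are independent of $H$. We use this throughout the section.

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{prop:cluster}, with probability $1-O(L^{-1})$ the event $\Omega$ holds and $|\mc{C}_{k_a}|=1$ for all $a$. On this event $P_{k_a}=\mbf{u}_{k_a}\mbf{u}_{k_a}^*$ and $|N\hat\lambda_{k_a}-N\lambda_{k_a}|\leq\delta$. So the two expectations in the theorem equal $\E\phi(\mc{O}^e)$ and $\E\phi(\mc{O}^g)$ up to $O(L^{-1})$, where $\phi$ ignores the components $\nu_{k_a}$. Now apply Proposition \ref{prop:comparison} with $\psi=\log(2+\phi)$.
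\end{proof}

The other two theorems rest on the following estimates. Let $\mc{G}_k:=\{\nu_k<3/2\}$.

\begin{proposition}\label{prop:tails}
Fix $m$ and $D$. Uniformly in distinct pairs $(k_a,x_a)\in\mc{K}\times[N]$ and in $0\leq s_a\leq D\log N$,
\begin{align}
\PP\Bigl(\bigcap_{a=1}^m\bigl(\{N|u_{k_a}(x_a)|^2>s_a\}\cap\mc{G}_{k_a}\bigr)\Bigr)&=\bigl(1+O(L^{-1})\bigr)\prod_{a=1}^mT(s_a),\label{eq:good}\\
\PP\bigl(\{N|u_{k_1}(x_1)|^2>s_1\}\setminus\mc{G}_{k_1}\bigr)&=O(L^{-1})\,T(s_1).\label{eq:bad}
\end{align}
\end{proposition}
\begin{proof}
We take one Gaussian vector $\mbf{g}_x$ for each distinct site $x$ among the $x_a$, and write $Z_{j,x}:=\sqrt N\ip{\mbf{u}_j}{\mbf{g}_x}$. Uniformly in $s\geq0$,
\begin{align}
T(s\pm\sigma)=\bigl(1+O(\sqrt\sigma)\bigr)T(s),\qquad e^{-\beta s/2}=O\bigl(\sqrt{1+s}\bigr)T(s).\label{eq:T}
\end{align}
In particular $\prod_aT(s_a)$ is at least a fixed power of $1/N$. We may therefore ignore $\Omega^c$, and the additive errors in Corollary \ref{cor:box} and Proposition \ref{prop:cluster}.

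By \eqref{eq:P}, the event in \eqref{eq:good} implies that $N\ip{\mbf{e}_{x_a}}{P_{k_a}\mbf{e}_{x_a}}\geq s_a$ and $\nu_{k_a}\leq3/2$ for all $a$. By Corollary \ref{cor:box}, its probability is at most $1+O(L^{-1})$ times the probability that
\begin{align*}
N\ip{\mbf{g}_{x_a}}{P_{k_a}\mbf{g}_{x_a}}>s_a-\sigma\quad\text{and}\quad\nu_{k_a}<2\qquad\text{for all }a.
\end{align*}
By \eqref{eq:P}, this forces $|Z_{k_a,x_a}|^2>s_a-\sigma$ for all $a$. These variables are independent, because the pairs are distinct. With \eqref{eq:T} we obtain the upper bound in \eqref{eq:good}.

For the lower bound, consider the event that $|Z_{k_a,x_a}|^2\geq s_a+\sigma$ and $|\mc{C}_{k_a}|=1$ for all $a$. By independence and Proposition \ref{prop:cluster}, it has probability $(1+O(L^{-1}))\prod_aT(s_a)$. It implies that $N\ip{\mbf{g}_{x_a}}{P_{k_a}\mbf{g}_{x_a}}\geq s_a+\sigma$ and $\nu_{k_a}\leq1$. Corollary \ref{cor:box} then bounds from below the probability that
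\begin{align*}
N\ip{\mbf{e}_{x_a}}{P_{k_a}\mbf{e}_{x_a}}>s_a\quad\text{and}\quad\nu_{k_a}<1+\sigma\qquad\text{for all }a.
\end{align*}
By \eqref{eq:P}, this event is contained in the event in \eqref{eq:good}.

We turn to \eqref{eq:bad} and drop the index $1$. The event implies that $N\ip{\mbf{e}_x}{P_k\mbf{e}_x}\geq s$ and $\nu_k\geq3/2$. By Corollary \ref{cor:box} and \eqref{eq:P}, its probability is at most
\begin{align}
2\,\PP\Bigl(|\mc{C}_k|\geq2,\ \sum_{j\in\mc{C}_k}|Z_{j,x}|^2>s-\sigma\Bigr).\label{eq:clustertail}
\end{align}
Condition on $H$ and suppose that $|\mc{C}_k|=r+1$. We use the Chernoff bound with parameter $\frac\beta2(1-1/\log N)$, together with \eqref{eq:T} and $s\leq D\log N$. It shows that the sum exceeds $s-\sigma$ with probability $O((\log N)^{r+3/2})\,T(s)$, uniformly in $r$. By Proposition \ref{prop:cluster}, the event $|\mc{C}_k|>\lfloor\log N\rfloor$ is negligible, and \eqref{eq:clustertail} is at most a constant times
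\begin{align*}
T(s)\sum_{r\geq1}L(C_1\delta)^r(\log N)^{r+3/2}=O\bigl(L\delta\log^{5/2}N\bigr)T(s)=O(L^{-1})\,T(s).
\end{align*}
This proves \eqref{eq:bad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $V$ be the number of $(k,x)\in\mc{J}$ for which $N|u_k(x)|^2>s$ and $\mc{G}_k$ holds. Let $V'$ be binomial with parameters $|\mc{J}|$ and $T(s)$, and put $\Lambda:=|\mc{J}|T(s)$. We must show that $\PP(M_{\mc{J}}>s)/\PP(V'\geq1)\to1$. By Proposition \ref{prop:tails}, for each fixed $m$,
\begin{align}
0\leq\PP(M_{\mc{J}}>s)-\PP(V\geq1)=O(\Lambda/L),\qquad\E\binom Vm=\bigl(1+O(L^{-1})\bigr)\E\binom{V'}m.\label{eq:factorial}
\end{align}
We also have $\E\binom{V'}{m}\leq\Lambda^m/m!$ and $\PP(V'\geq1)\geq1-e^{-\Lambda}\geq\Lambda/(1+\Lambda)$.

Fix $\Lambda_0\geq1$ and $\ell\in\mathbb{N}$. If $\Lambda\leq\Lambda_0$, we apply the Bonferroni inequality
\begin{align*}
\Bigl|\PP(V\geq1)-\sum_{m=1}^{\ell}(-1)^{m-1}\E\binom Vm\Bigr|\leq\E\binom V{\ell+1}
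\end{align*}
to both $V$ and $V'$. This gives
\begin{align*}
\Bigl|\frac{\PP(M_{\mc{J}}>s)}{\PP(V'\geq1)}-1\Bigr|\leq(1+\Lambda_0)\frac{3\Lambda_0^{\ell}}{(\ell+1)!}+O(L^{-1}).
\end{align*}
If $\Lambda>\Lambda_0$, then \eqref{eq:factorial} gives $\PP(V\geq1)\geq(\E V)^2/\E V^2\geq(1-o(1))\Lambda/(1+\Lambda)$. So both probabilities lie between $(1-o(1))\Lambda_0/(1+\Lambda_0)$ and $1$. We conclude by letting $N$, then $\ell$, then $\Lambda_0$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Since $|\mc{J}|\to\infty$ and $|\mc{J}|\leq N^2$, for fixed $t$ the level $s=b_{|\mc{J}|}+t$ lies in $[0,5\log N]$, and $|\mc{J}|T(s)\to e^{-\beta t/2}$. The Gumbel law now follows from Theorem \ref{thm2}.

For the point process, delete the points $(k,x)$ for which $\mc{G}_k$ fails. By \eqref{eq:bad}, with probability tending to one this changes nothing in $(t,\infty)$. By \eqref{eq:good}, the $m$-th factorial moment measure of the remaining process gives $\prod_a(t_a,\infty)$ a mass that converges to $\prod_ae^{-\beta t_a/2}$. Taking differences, the counts in finitely many disjoint intervals have joint factorial moments converging to those of independent Poisson variables with the stated means. The method of moments completes the proof.
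\end{proof}

\appendix
\section{Proofs for section \ref{sec:prelim}}
We first state the results that we quote. Let $m_{sc}$ be the Stieltjes transform of the semicircle law, and recall that $|m_{sc}|\leq1$.

\begin{lemma}[\cite{ER}]\label{lem:ER}
In case (B), fix $\xi,\kappa_0>0$. W.o.p., for all $x,y$, all $E,\lambda_i,\lambda_j\in[-2+\kappa_0,2-\kappa_0]$ and all $N^{-1+\xi}\leq v\leq1$,
\begin{align}
|G_{xy}(E+iv)-m_{sc}(E+iv)\delta_{xy}|&\leq\frac{N^\xi}{\sqrt{\min(Nv,W\sqrt v)}},\label{eq:ERlocal}\\
|\ip{\mbf{u}_i}{A^x\mbf{u}_j}|&\leq\frac{N^\xi}{N}\cdot\frac{\sqrt N}{W}.\label{eq:ERque}
\end{align}
\end{lemma}
The first bound is the local law of \cite{ER}. The second is their QUE estimate for the traceless observable $A^x$. In resolvent form it is their traceless two-resolvent bound $\tr[\Im G(z)A^x\Im G(z')A^x]\leq N^{\xi}N/W^2$ at $\Im z=\Im z'=N^{-1+\xi}$. At $\Re z=\lambda_i$ and $\Re z'=\lambda_j$ this trace is at least $N^{2-2\xi}|\ip{\mbf{u}_i}{A^x\mbf{u}_j}|^2$, which gives \eqref{eq:ERque} since $\xi$ is arbitrary.

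\begin{lemma}[\cite{HKM,BvH}]\label{lem:HKM}
Let $X$ be real symmetric with zero diagonal. Suppose that its entries above the diagonal are independent and centred, with variance $1/N$ and modulus at most $1/q$, where $\log^3N\leq q\leq\sqrt N$. Then $\|X\|\leq4$ w.o.p. Moreover, uniformly in $z$ with $\Im z=\log^{13}N/(4N)$, we have $\max_{x,y}|(X-z)^{-1}_{xy}|\leq3/2$ w.o.p.
\end{lemma}
The norm bound follows from \cite[Corollary 3.12 and Remark 3.13]{BvH}. The resolvent bound is \cite[Theorem 2.2]{HKM} with $f=0$, $r=\lceil\log^2N\rceil$ and $t$ a large constant.

\begin{proof}[Proof of Proposition \ref{prop:models}]
By \eqref{eq:monotone}, in order to verify (R3) it is enough to show that w.o.p.
\begin{align}
\max_{x,y}\,\sup_{E\in\mc{I}}\Bigl|G_{xy}\Bigl(E+\frac{iL}{4N}\Bigr)\Bigr|\leq2.\label{eq:enough}
\end{align}

\emph{Case (B).} Take $f=0$, $\eps=N^{-\min(\tau/2,1/10)}$ and $L=\eps^{-1/C_0}$. The moment assumptions and $S_{xy}\leq C/W$ give (R1), and also $|X_{xy}|\leq\eps$ w.o.p. At a fixed value of $v$, \eqref{eq:ERlocal} implies that the semicircle law holds w.o.p. Hence there is a $\kappa_0>0$ such that w.o.p.\ $|\lambda_k|\leq2-2\kappa_0$ for all $k\in\mc{K}$. This gives (R2) with $\mc{I}=[-2+\kappa_0,2-\kappa_0]$.

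We now take $\xi$ small. Then \eqref{eq:ERlocal} gives \eqref{eq:enough}, and \eqref{eq:ERque} gives the first half of (R4). Since $\tr A^x=0$ and $\tr|A^x|\leq2$, the bound \eqref{eq:ERlocal} also gives $|\tr A^xG(E+i\eps)|\leq2N^\xi(W\eps)^{-1/2}\leq\eps$.

\emph{Case (G).} Take $L=\log^{13}N$, $C_*=26C_0+1$, $\mc{I}=[-5,5]$ and $\kappa_0=1$, so that $q\geq9/\eps$. Here $f=Np/q\geq q$, and $X=H-f\mbf{e}\mbf{e}^*$ satisfies the assumptions of Lemma \ref{lem:HKM} and (R1). Suppose that $\|X\|\leq4$. By interlacing, $|\lambda_k|\leq4$ for $k\leq N-1$. For $\lambda_i\in\mc{I}$, the equation $f\ip{\mbf{e}}{\mbf{u}_i}\mbf{e}=(\lambda_i-X)\mbf{u}_i$ gives $|\ip{\mbf{e}}{\mbf{u}_i}|\leq9/q\leq\eps$. This proves (R2). Since $A^x=-N^{-1}\mbf{e}_x\mbf{e}_x^*$, condition (R4) follows from (R3) and $\|G(E+i\eps)\|\leq1/\eps$.

It remains to prove \eqref{eq:enough}. Fix $z=E+iv$ with $E\in\mc{I}$ and $v=L/(4N)$. Put $R=(X-z)^{-1}$ and $\mbf{w}=R\mbf{e}$. Then
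\begin{align*}
G=R-\frac{\mbf{w}\mbf{w}^T}{f^{-1}+\ip{\mbf{e}}{R\mbf{e}}},\qquad\Im\ip{\mbf{e}}{R\mbf{e}}=v\|\mbf{w}\|^2,
\end{align*}
and so
\begin{align}
|G_{xy}-R_{xy}|\leq\frac{\|\mbf{w}\|_\infty^2}{v\|\mbf{w}\|^2}.\label{eq:rankone}
\end{align}
Let $t_x:=w(x)/R_{xx}$ and $\mbf{w}^{(x)}:=\mbf{w}-t_xR\mbf{e}_x$. This vector vanishes at $x$ and satisfies $(X-z)\mbf{w}^{(x)}=\mbf{e}-t_x\mbf{e}_x$. The coordinates $y\neq x$ of this equation show that $\mbf{w}^{(x)}$ is independent of row $x$ of $X$. The coordinate $x$ gives $t_x=N^{-1/2}-\sum_yX_{xy}w^{(x)}(y)$. By Bernstein's inequality, w.o.p.
\begin{align*}
|t_x|\leq\frac1{\sqrt N}+\frac{\log N}{\sqrt N}\|\mbf{w}^{(x)}\|+\frac{\log^2N}{q}\|\mbf{w}^{(x)}\|_\infty\qquad\text{for all }x.
\end{align*}
Put $t=\max_x|t_x|$. By Lemma \ref{lem:HKM} and $\|R\mbf{e}_x\|^2=\Im R_{xx}/v$, w.o.p.
\begin{align*}
\|\mbf{w}\|_\infty\leq2t,\qquad\|\mbf{w}^{(x)}\|_\infty\leq4t,\qquad\|\mbf{w}^{(x)}\|\leq\|\mbf{w}\|+t\sqrt{2/v},\qquad\|\mbf{w}\|\geq\frac1{10}.
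\end{align*}
Both $\log N/\sqrt{Nv}$ and $\log^2N/q$ tend to zero, so $t=O(N^{-1/2}\log N)\|\mbf{w}\|$. Thus \eqref{eq:rankone} is $O(L^{-1}\log^2N)=o(1)$. A net of mesh $N^{-3}$ in $E$ now gives \eqref{eq:enough}.
\end{proof}

\end{document}
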